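\documentclass[reqno]{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}

\title[Optimal Rates for Surface Tensions]{Optimal Convergence Rates for the Surface Tension of Phase Transitions in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We determine how fast the cell formula for the homogenized surface tension of a heterogeneous Allen--Cahn energy converges. For smooth isotropic Poisson media in dimension $N\ge3$, the error on a cube of side $T$ is $T^{-1+o(1)}$, and the exponent is sharp. For general locally generated media we obtain the exponent $1-1/N$ and a quantitative $\Gamma$-convergence theorem, with no assumption on the surface tension. In isotropic media we also prove large-scale regularity of interfaces.

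\section{Introduction}

\subsection{The Setting and Statements of the Main Results}
We consider the energy
\[
\En(u;U):=\int_U\Big[\frac12|\nabla u|^2+a(x)W(u)\Big]dx,\qquad W(u):=(1-u^2)^2,
\]
on \emph{configurations}, meaning $H^1_{\rm loc}$ functions with values in $[-1,1]$. At large scales such energies behave like an anisotropic perimeter, in periodic media \cite{CFHP} and in stationary ergodic media \cite{Mo}. The density $\sigma$ of this perimeter is the limit of a cell formula. Choksi, Fonseca, Lin and Venkatraman \cite{CFLV} raised the problem of bounding $\sigma$, and gave explicit bounds for periodic $a$ which are separated by a fixed gap. Our goal is to find two-sided bounds that converge to $\sigma$ at the best possible rate, in random media of arbitrary contrast.

Let $N\ge2$ and $d:=N-1$. We write $x=(x',x_N)$ and use the following notation.
\begin{itemize}
\item \underline{Cubes and half-spaces:} $Q_\nu$ is a centered unit cube with two faces normal to $\nu\in\mathbb S^{N-1}$, and $H_\nu:=\{x\cdot\nu>0\}$.
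\item \underline{Sets:} $X^t$ is the open $t$-neighborhood of $X$. The perimeter of $A$ in $U$ is $P(A;U)$, and $P_\sigma(A;U)$ is the perimeter with density $\sigma$.
\item \underline{Profiles:} $\chi_A:=2\cdot\one_A-1$ and $v_A:=\rho*\chi_A$, where $\rho\in C_c^\infty(B_1)$ is a fixed probability density.
\end{itemize}
The cell formula is
\[
\sigma_T(\nu):=T^{-d}m(TQ_\nu,H_\nu),\qquad
m(D,A):=\min\{\En(u;D):u=v_A\text{ on }\partial D\}.
\]
We always assume (H1) and (H2) below. Hypothesis (H3) is a special case of them.
\begin{itemize}
\item[(H1)] $a$ is measurable and $0<\theta\le a\le\Theta$.
\item[(H2)] There are i.i.d.\ random variables $(\omega_z)_{z\in\ZZ^N}$, a number $\ell_0$ and a measurable function $\mathsf a$ with $a(x+z)=\mathsf a\big(x,(\omega_{z+z'})_{|z'|\le\ell_0}\big)$ for $x\in[0,1)^N$ and $z\in\ZZ^N$.
\item[(H3)] $a(x)=\Psi\big(\sum_{z\in\omega}\kappa(x-z)\big)$. Here $\omega$ is a Poisson process of unit intensity in $\RR^N$, $\kappa\in C^2_c(B_1)$ is radial, and $\Psi\in C^2(\RR;[\theta,\Theta])$ has bounded first and second derivatives.
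\end{itemize}
Periodic media, random checkerboards and Poisson inclusions all satisfy (H2). Constants $c,C$ depend only on $N$, $\rho$ and the data in these hypotheses. We set $\sigma:=\lim_{T\to\infty}\EE\sigma_T$; the existence of the limit is reproved below. Our main result is the following.

\begin{theorem}\label{t.opt}
Let $N\ge3$ and assume (H3). For every $\ve>0$ there is $C_\ve$ such that, for all $\nu$ and all $T\ge C$,
\[
c\,T^{-1}\le\EE\sigma_T(\nu)-\sigma(\nu)\le C_\ve T^{-1+\ve}.
\]
\end{theorem}

The proof starts from an estimate valid for all media.

\begin{theorem}\label{t.gen}
The one-homogeneous extension of $\sigma$ is a norm. For all $\nu$, $T\ge C$ and $t>0$,
\begin{gather*}
-CT^{-1}\le\EE\sigma_T(\nu)-\sigma(\nu)\le C(\log T)^{1/N}\,T^{-1+1/N},\\
\PP\big(|\sigma_T(\nu)-\EE\sigma_T(\nu)|>t\,T^{-d/2}\big)\le Ce^{-ct^2}.
\end{gather*}
\end{theorem}

In the setting of Theorem \ref{t.opt} we therefore have $\EE|\sigma_T-\sigma|=T^{-1+o(1)}$. The next theorem quantifies both halves of $\Gamma$-convergence, uniformly over all configurations and sets.

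\begin{theorem}\label{t.gamma}
For each integer $L\ge C$, with probability at least $1-e^{-\sqrt L}$, the following holds for every open set $U$ such that $V:=U^{L^2}\subset B_{\exp\sqrt L}$.
\begin{itemize}
\item[(a)] For every configuration $u$ there is a set $E$ with
\[
P_\sigma(E;U)+L^{-2}\|u-\chi_E\|^2_{L^2(U)}\le(1+CL^{-1/4})\,\En(u;V).
\]
\item[(b)] For every set $E$ there is a configuration $u$ with
\[
\En(u;U)+L^{-2}\|u-\chi_E\|^2_{L^2(U)}\le(1+CL^{-1/4})\,P_\sigma(E;V).
\]
\end{itemize}
\end{theorem}

The \emph{interface} of a minimizer is $\Gamma:=\{|u|\le0.9\}$. We call $u$ \emph{$\beta$-flat in $B_r(x)$ in direction $\nu$} if $\pm u(y)>0.9$ for all $y\in B_r(x)$ with $\pm(y-x)\cdot\nu>\beta r$.

\begin{theorem}\label{t.reg}
Suppose that $\sigma$ is constant on the sphere, as it is under (H3). There are $\alpha,\beta_0>0$ such that for each $h\ge C$, with probability at least $1-e^{-h^\alpha}$, the following holds. Let $u$ be a minimizer in $B_R(x)$, where $R\ge h$, $|x|\le e^{h^\alpha}$ and $x\in\Gamma$. Suppose that $u$ is $\beta$-flat in $B_R(x)$ in direction $\nu$, with $\beta\le\beta_0$. Then, for every $r\in[h,R]$, $u$ is $C(\beta(r/R)^\alpha+r^{-\alpha})$-flat in $B_r(x)$ in a direction $\nu_r$ with $|\nu_r-\nu|\le C(\beta+r^{-\alpha})$.

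If $N\le7$, then almost surely every entire minimizer has its interface within $O(|x|^{1-\alpha})$ of a hyperplane as $|x|\to\infty$.
\end{theorem}

\subsection{Motivation with Connections to Periodic Media and Random Surfaces}
When $a$ is constant or periodic, there are minimizers whose interface stays at bounded distance from a given plane \cite{CL,Va}. Cutting one of them to the boundary data costs $O(T^{d-1})$, so $\sigma_T-\sigma=O(1/T)$. In a random medium such minimizers are not available, and in low dimensions interfaces are expected to be rough. Subadditivity still bounds $\sigma$ from above by $\EE\sigma_T+C/T$. The difficulty is the lower bound.

For first-passage percolation, which corresponds to $N=2$, Alexander \cite{Al} obtained the rate $T^{-1/2}\log T$. Theorem \ref{t.gen} is a counterpart for hypersurfaces. The study of random minimal cuts goes back to Kesten \cite{Ke}. Their fluctuations have been estimated in \cite{BR,DG}, and our concentration bound is of that standard type. Such bounds do not control the systematic error $\EE\sigma_T-\sigma$. The quantitative theory of Armstrong and Smart \cite{AS} requires uniform convexity, which $\En$ lacks.

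Agresti, Clozeau and Fischer have announced a convergence rate for the cell formula of the effective toughness in fracture mechanics. We know this work only from its announcement, and claim no priority for the existence of some algebraic rate in sharp interface models. To our knowledge, the sharp exponent in Theorem \ref{t.opt} is new. Theorem \ref{t.reg} is a large-scale analogue of Savin's theorem \cite{Sa} in random media.

\subsection{Outline of the Proofs and Discussion}
The expected minimal energy in a box, as a function of the boundary data, has a convex extension. This is Lov\'asz's extension \cite{Lo}; see \cite{CT} for convexification in periodic perimeter problems. By Jensen's inequality, flat data are cheapest on average. However, the data which a large minimizer induces on a box of side $L$ depend on the medium inside that box. Rounding the data at resolution $r$ costs $r/L$ per unit area, and a union bound over the rounded data costs about $(Lr^{N-2})^{-1/2}$. The choice $r\approx L^{1/N}$ leads to Theorems \ref{t.gen} and \ref{t.gamma} (Sections \ref{s.basic}--\ref{s.gen}). Theorem \ref{t.reg} follows by an iteration in the manner of \cite{AS} (Section \ref{s.reg}).

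For Theorem \ref{t.opt}, the rounding is too expensive. In Section \ref{s.opt} we instead straighten the interface by shearing it \emph{together with the Poisson points}. The cost is then quadratic in the slope. The shear depends on the medium, but its component of wavelength $k$ moves only a layer of width $k$. This makes a union bound over all scales affordable exactly when $N\ge3$. A reflection argument then closes a recursion for the mean square slope. Shear invariance is used for harmonic random surfaces in \cite{DEHP} and for geodesics in \cite{BD}. Multiscale union bounds appear in \cite{DW,OPW}.

We obtain the sharp exponent only under (H3), and we do not remove the factor $T^\ve$. We do not claim that entire minimizers with nonempty interface exist.

\section{Basic Properties of the Localized Energies}\label{s.basic}
A \emph{box} $D$ is an open rectangular parallelepiped, of any orientation, with all sides at least $4$. Its \emph{collar} is $S:=\{x\in D:\operatorname{dist}(x,\partial D)<1\}$. Since $W(u)\le4|u\pm1|^2$, we have
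\begin{equation}\label{e.profile}
\En(v_A;U)+\int_U|v_A-\chi_A|^2\le CP(A;U^1).
\end{equation}
With the constant $\Lambda$ of Lemma \ref{l.glue}, define
\[
G(D,A):=\min_u\Big\{\En(u;D)+\Lambda\int_S|u-\chi_A|^2\Big\},\qquad\bar G:=\EE G .
\]
This vanishes if $\chi_A$ is constant on $S$. By Lemma \ref{l.glue} and by inspection,
\begin{equation}\label{e.G}
\begin{gathered}
m(D,A)\le G(D,A)+CP(A;S^1),\\
|G(D,A)-G(D,A')|\le4\Lambda|S\cap(A\triangle A')|.
\end{gathered}
\end{equation}
For a bounded function $w$ on $S$ and $p\in\RR^N$, put
\[
\hat G(D,w):=\int_\RR\bar G(D,\{w>t\})\,dt,\qquad\tau_D(p):=|D|^{-1}\hat G(D,x\cdot p).
\]

\begin{lemma}\label{l.convex}
The functional $\hat G(D,\cdot)$ is convex, even, positively one-homogeneous and invariant under adding constants. It is $4\Lambda$-Lipschitz for the norm of $L^1(S)$. Moreover, $0\le\tau_D(p)\le C|p|$.
\end{lemma}
\begin{proof}
Only convexity does not follow at once from \eqref{e.profile}, \eqref{e.G} and the evenness of $W$. Let $u_1,\dots,u_n$ be minimizers for $G(D,A_1),\dots,G(D,A_n)$. Arrange the $u_i$ pointwise in decreasing order, and do the same with the $\chi_{A_i}$. This preserves $\sum_i\En(u_i;D)$ and does not increase $\sum_i|u_i-\chi_{A_i}|^2$. Hence $\hat G(D,\sum_i\one_{A_i})\le\sum_i\bar G(D,A_i)$. Applied to level sets, this gives $\hat G(D,w+w')\le\hat G(D,w)+\hat G(D,w')$ for integer-valued $w,w'$. Scaling and approximation give it in general.
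\end{proof}

\begin{lemma}\label{l.conc}
If $X=G(D,A)$ or $X=m(D,A)$, then $\PP\big(|X-\EE X|>t\sqrt{\EE X}\big)\le Ce^{-ct^2}$.
\end{lemma}
\begin{proof}
Let $u$ be a minimizer for the medium $\omega$, and let $\alpha_z:=\Theta\int_{D\cap B_C(z)}W(u)\le C$. Then $X(\omega')\le X(\omega)+\sum_{z:\,\omega'_z\ne\omega_z}\alpha_z$ for every $\omega'$, and $\sum\alpha_z^2\le CX(\omega)$. Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Ta} therefore gives
\[
\PP(X\le s)\,\PP(X\ge s+t)\le e^{-ct^2/s}.
\]
Taking $s$ or $s+t$ to be a median shows that $X$ is sub-Gaussian about its median, with variance parameter at most $C\,\EE X$. The claim follows.
\end{proof}

\section{Bounds on the Error Terms}\label{s.err}
In this section $D\subset B_{NL}$ is a box with sides in $[L/4,L]$. We fix $R\ge L$ and $\delta\in(0,1/2]$ with
\begin{equation}\label{e.par}
\delta^NL^{N-1}\ge\log R,
\end{equation}
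and set $r:=\delta L\ge1$, $\ell:=L/\delta$ and $\lambda:=\delta/\ell$. Stationarity gives $\bar G(D+y,A)=\bar G(D,A-y)$ for $y\in\ZZ^N$.

\begin{proposition}\label{p.unif}
With probability at least $1-1/R$, for all $y\in\ZZ^N\cap B_R$ and all sets $A$,
\[
|G(D+y,A)-\bar G(D+y,A)|\le\delta\,\bar G(D+y,A)+CP(A;S^{Cr}+y).
\]
\end{proposition}
\begin{proof}
Consider the cubes of a fixed grid of side $r$ which meet $S+y$. There are at most $CL^N$ of them, and they are connected through common faces. Let $B$ be a union of some of these cubes. Let $n$ be the number of adjacent pairs with exactly one cube in $B$. These pairs determine $B$ up to complement, so there are at most $2(CL^N)^n$ sets with a given $n$. If $n=0$, then $G=\bar G=0$. For $n\ge1$, apply Lemma \ref{l.conc} with $t^2=C_1n\log R$ and $C_1$ large. A union bound shows that, with probability at least $1-1/R$, for all $y$ and $B$,
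\[
|G-\bar G|(D+y,B)\le\sqrt{C_1n\log R\;\bar G(D+y,B)}\le\delta\,\bar G(D+y,B)+C_1nr^{N-1}.
\]
The last step uses \eqref{e.par}.

Given $A$, let $B$ consist of those cubes $q$ with $|A\cap q|\ge|q|/2$. The relative isoperimetric inequality, on pairs of adjacent cubes, gives $nr^{N-1}\le CP(A;S^{Cr}+y)$. By the trace and Poincar\'e inequalities, $(A\triangle B)\cap q$ has total perimeter at most $CP(A;q)$. Its volume in any slab of unit width is therefore at most $CP(A;q)$. Since $S+y$ lies in $2N$ such slabs,
\[
|(S+y)\cap(A\triangle B)|\le CP(A;S^{Cr}+y).
\]
The conclusion follows from \eqref{e.G}.
\end{proof}

\begin{proposition}\label{p.gamma}
On the event of Proposition \ref{p.unif}, let $U$ be open with $V:=U^{C\ell}\subset B_R$.
\begin{itemize}
\item[(a)] For every configuration $u$ there is a set $E$ with
\[
P_{\tau_D}(E;U)+\lambda\|u-\chi_E\|_{L^2(U)}^2\le(1+C\delta)\En(u;V).
\]
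\item[(b)] If $D=(0,L)^N$ with $L$ an integer, then for every set $E$ there is a configuration $u$ with
\[
\En(u;U)+\lambda\|u-\chi_E\|_{L^2(U)}^2\le P_{\tau_D}(E;V)+C\delta P(E;V).
\]
\end{itemize}
\end{proposition}
\begin{proof}
Let $K$ be a smooth probability density supported in $B_\ell$ with $\|\nabla K\|_{L^1}\le C/\ell$. As $y$ ranges over $\ZZ^N$, a point belongs to at most $(1+C/L)|D|$ of the sets $D+y$. It belongs to at most $C|D|/L$ of the sets $S+y$, and to at most $C\delta|D|$ of the sets $S^{Cr}+y$.

For $Y\subset\ZZ^N$ write $Y_*:=Y+[0,1)^N$. For smooth $w$ we have
\begin{equation}\label{e.taylor}
\Big|\frac1{|D|}\sum_{y\in Y}\hat G(D,w(\cdot+y))-\int_{Y_*}\tau_D(\nabla w)\Big|\le CL\int_{(Y_*)^{CL}}|\nabla^2w|.
\end{equation}
To see this, replace $w$ on $S+y$ by its affine Taylor polynomial at $x\in y+[0,1)^N$, use Lemma \ref{l.convex}, and integrate in $x$. The displacements lie in $S^{\sqrt N}$, which has volume at most $C|D|/L$. For each displacement, the remainder has $L^1$ norm at most $CL^2\|\nabla^2w\|_{L^1}$.

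Let $\Phi(u):=u-u^3/3$, so that $|\nabla\Phi(u)|$ is bounded by a multiple of the energy density.

(a) By the coarea formula there is $|t|\le1/2$ such that $A:=\{u>t\}$ satisfies
\[
P(A;V)+\int_V|u-\chi_A|^2\le C\En(u;V).
\]
Use $u$ as a competitor for $G(D+y,A)$, and apply Proposition \ref{p.unif}. The counts above give
\begin{equation}\label{e.sum}
\frac1{|D|}\sum_{y\in\ZZ^N\cap U^{N\ell+2N}}\bar G(D,A-y)\le(1+C\delta)\En(u;V).
\end{equation}
Set $w:=K*\one_A$ and $w_0:=\int K(z)\one_A(\cdot-\lfloor z\rfloor)\,dz$, with integer parts taken coordinatewise. Let $Y$ be the set of $y\in\ZZ^N$ for which $y+[0,1)^N$ meets $U$. The function $w_0$ is a convex combination of lattice translates of $\one_A$. By Lemma \ref{l.convex}, $|D|^{-1}\sum_{y\in Y}\hat G(D,w_0(\cdot+y))$ is at most the left side of \eqref{e.sum}.

On $U^{CL}$ we have $\|w-w_0\|_{L^1}\le CP(A;V)$ and $\|\nabla^2w\|_{L^1}\le CP(A;V)/\ell$. The Lipschitz bound and \eqref{e.taylor} now give
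\[
\int_U\tau_D(\nabla w)\le(1+C\delta)\En(u;V).
\]
Also $\lambda\|w-\one_A\|_{L^1(U)}\le\delta P(A;V)$. By the coarea formula, some level set $E$ of $w$ has the stated property.

(b) Let $w:=K*\one_E$ and $A_t:=\{w>t\}$. For $t\in(0,1)$ and $k\in\{0,\dots,L-1\}^N$, consider the cubes $D+y$ with $y\in k+L\ZZ^N$ which meet $U$. Let $u$ be the minimizer for $m(D+y,A_t)$ on each of them, and let $u=v_{A_t}$ elsewhere. By \eqref{e.G} and Proposition \ref{p.unif},
\[
\En(u;D+y)\le(1+\delta)\bar G(D+y,A_t)+CP(A_t;S^{Cr}+y).
\]
Sum over $y$, and average over $k$ and $t$. By \eqref{e.taylor}, the coarea formula and the convexity of $\tau_D$, the result is at most $P_{\tau_D}(E;V)+C\delta P(E;V)$.

Next, $|u-v|^2\le C|\Phi(u)-\Phi(v)|$ on $[-1,1]$. The $L^1$ Poincar\'e inequality with zero boundary values gives
\[
\int_{D+y}|u-v_{A_t}|^2\le CL\big(\En(u;D+y)+\En(v_{A_t};D+y)\big).
\]
Together with \eqref{e.profile} and $\|w-\one_E\|_{L^1(U)}\le\ell P(E;V)$, this bounds the average of $\lambda\|u-\chi_E\|^2_{L^2(U)}$ by $C\delta P(E;V)$. Some choice of $k$ and $t$ does at least as well as the average.
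\end{proof}

\section{The Proof of Theorem \ref{t.gen} and Theorem \ref{t.gamma}}\label{s.gen}
Write $\tau_L:=\tau_{(0,L)^N}$ and $\delta_L:=(\log L)^{1/N}L^{-1+1/N}$.

\begin{proof}[Proof of Theorem \ref{t.gen}]
The concentration estimate is Lemma \ref{l.conc}.

\textbf{Step A.} Let $D$ be as in Section \ref{s.err}, with $L$ large, and let $L_1\in[\sqrt L,L^2]$ be an integer. We claim that
\begin{equation}\label{e.compare}
\tau_D(\nu)\le\tau_{L_1}(\nu)+C\delta,\qquad\delta:=\delta_{\min(L,L_1)}.
\end{equation}
Take $R=L^{11}$, $R_0=L^{10}$ and $U=R_0Q_\nu$. Choose a medium for which Proposition \ref{p.gamma} holds both for $D$ and for $(0,L_1)^N$, with parameters $C\delta_L$ and $C\delta_{L_1}$. In both cases $\ell$ and $1/\lambda$ are at most $L^6$. Apply (b) to $H_\nu$ in $U^{CL^6}$, and then apply (a) in $U$. We obtain a set $E$ with
\[
P_{\tau_D}(E;U)\le(\tau_{L_1}(\nu)+C\delta)R_0^d,\qquad|(E\triangle H_\nu)\cap U|\le CL^6R_0^d .
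\]
Let $\xi$ be a subgradient of $\tau_D$ at $\nu$. Let $\eta$ be a cutoff in $U$ which equals $1$ on $(1-\delta)U$ and has $|\nabla\eta|\le C/(\delta R_0)$. Integrating by parts,
\[
P_{\tau_D}(E;U)\ge\int\eta\,\xi\cdot\nabla\one_E\ge(\tau_D(\nu)-C\delta)R_0^d-\frac{CL^6R_0^d}{\delta R_0}.
\]
This proves \eqref{e.compare}.

In particular, $|\tau_L-\tau_{L_1}|\le C\delta_L$ on the sphere for integers $L\le L_1\le L^2$. Summing along $L,L^2,L^4,\dots$, we find that $\tau_L$ converges to a convex, even, one-homogeneous function $\tau$. On the sphere,
\begin{equation}\label{e.tau}
|\tau_L-\tau|\le C\delta_L,\qquad\tau_D\le\tau+C\delta_L .
\end{equation}

\textbf{Step B.} We bound $\EE\sigma_T$ from above. Let $D$ be the centered box parallel to $Q_\nu$ with height $T/4$ in direction $\nu$ and all other sides $T-C_0$, where $C_0$ is a large constant. For $|t|\le T/8-C_0$, choose $z\in\ZZ^N$ within $\sqrt N$ of $t\nu$. Then $D^2\subset TQ_\nu+z$. Take the minimizer for $m(D,\{x\cdot\nu>t\})$ and interpolate it to $v_{H_\nu+z}$ in $D^1\setminus D$. By \eqref{e.G} and stationarity,
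\[
T^d\,\EE\sigma_T(\nu)\le\bar G(D,\{x\cdot\nu>t\})+CT^{d-1}.
\]
Averaging in $t$ gives $\EE\sigma_T(\nu)\le\tau_D(\nu)+C/T\le\tau(\nu)+C\delta_T$.

\textbf{Step C.} We bound $\EE\sigma_T$ from below. Let $D=(0,L)^N$ and $A=\{x\cdot\nu>t\}$. Place lattice translates of $TQ_\nu$ with centers within $\sqrt N$ of a square grid of spacing $T+C$ in $\partial A$. Keep those lying in $D\setminus S^2$. Use the cell minimizer in each of them, and interpolate to $v_A$ in the surrounding unit layer. This gives
\[
\bar G(D,A)\le(\EE\sigma_T(\nu)+C/T)\,P(A;D)+CP(A;S^{CT}).
\]
Integrating in $t$ and letting $L\to\infty$, we get $\tau(\nu)\le\EE\sigma_T(\nu)+C/T$.

Thus $\sigma=\tau$ and the stated bounds hold. Integrating $|\nabla\Phi(u)|$ along lines parallel to $\nu$ gives $\sigma_T\ge c$, so $\sigma$ is a norm.
\end{proof}

The function $\tau$ depends neither on $\rho$ nor on the choice of $Q_\nu$. Hence $\sigma$ is constant on the sphere under (H3).

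\begin{proof}[Proof of Theorem \ref{t.gamma}]
Apply Proposition \ref{p.gamma} with $D=(0,L)^N$, $R=e^{\sqrt L}$ and $\delta=L^{-1/4}$, which satisfy \eqref{e.par}. Then $C\ell\le L^2$ and $\lambda\ge L^{-2}$. Use \eqref{e.tau} to replace $\tau_L$ by $\sigma$.
\end{proof}

\section{Properties of Minimizers in Isotropic Media}\label{s.reg}
From now on $\sigma$ is a constant. We use two known results.

\smallskip
\noindent\textbf{(D)} \cite{CC,FV}. Let $u$ minimize $\En$ in $B_r(x)$, with $r\ge C$. Then $|\nabla u|\le C$ in $B_{r-1}(x)$ and $\En(u;B_{r-1}(x))\le Cr^d$. If $\pm u(x)\ge-0.9$, then $|\{\pm u>1/2\}\cap B_r(x)|\ge cr^N$.

\smallskip
\noindent\textbf{(R)} \cite[Chapters 21, 24, 26]{Ma}. Call $F$ a \emph{$\lambda$-minimizer} in $B_r$ if $P(F;B_r)\le P(F';B_r)+\lambda|F\triangle F'|$ whenever $F\triangle F'\Subset B_r$. If $\lambda r\le1$, then $F$ and its complement each fill a fixed fraction of every ball in $B_r$ centered on $\partial F$. Suppose also that $F$ agrees with $H_\nu$ in $B_r\cap\{|x\cdot\nu|>\beta r\}$, and that $\beta':=\beta+\sqrt{\lambda r}\le c$. Then, in $B_{cr}$, $F$ is the region above the graph of a function $f$ on $\nu^\perp$ with $\|\nabla f\|_\infty+r^{1/4}[\nabla f]_{C^{1/4}}\le C\beta'$.

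\begin{lemma}\label{l.approx}
Let $r\ge C$, $\gamma:=1/80$ and $L:=\lfloor r^{1/10}\rfloor$. Suppose that the event of Theorem \ref{t.gamma} holds, and that $u$ minimizes $\En$ in $B_{4r}(x)\subset B_{\exp\sqrt L}$. Then there is an $r^{-1-\gamma}$-minimizer $F$ in $B_r(x)$ with $\|u-\chi_F\|^2_{L^2(B_r(x))}\le Cr^{N-\gamma}$.
\end{lemma}
\begin{proof}
All balls are centered at $x$. Put $w=\sqrt r$. By (D) there is $t\in(2r,3r)$ with $\En(u;B_{t+3w}\setminus B_t)\le Cr^{d-1/2}$. Theorem \ref{t.gamma}(a) in $U=B_{t+2w}$ gives a set $E$ with
\[
\sigma P(E;U)\le\En(u;B_t)+Cr^{d-1/40},\qquad\|u-\chi_E\|^2_{L^2(U)}\le Cr^{d+1/5}.
\]
Let $F$ minimize $P(F;U)+r^{-1-\gamma}|F\triangle E|$ among sets equal to $E$ outside $B_t$. Then $F$ is an $r^{-1-\gamma}$-minimizer in $B_t$. Theorem \ref{t.gamma}(b) gives $v$ with
\[
\En(v;B_{t+w})\le\sigma P(F;U)+Cr^{d-1/40},\qquad\|v-\chi_F\|^2_{L^2(B_{t+w})}\le Cr^{d+1/5}.
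\]
Interpolate linearly from $v$ to $u$ across a unit shell in $B_{t+w}\setminus B_t$. The energy in the shell is bounded by a multiple of the energies of $u$ and $v$ there, plus $\int|u-v|^2$. For the best of the $\lfloor w\rfloor$ shells, this is at most $Cr^{d-3/10}$.

Minimality of $u$ gives $\En(u;B_t)\le\En(v;B_{t+w})+Cr^{d-3/10}$. Therefore
\[
r^{-1-\gamma}|F\triangle E|\le P(E;U)-P(F;U)\le Cr^{d-1/40},
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.reg}]
We work on the events of Theorem \ref{t.gamma} for all $L\ge\lfloor(h/4)^{1/10}\rfloor$. For $\alpha\le1/30$ and $h\ge C$, their intersection has the required probability, and Lemma \ref{l.approx} applies at all radii used below.

Suppose that $u$ is $\beta$-flat in $B_{4r}(x)$. Let $F$ be given by Lemma \ref{l.approx}, and put $t:=Cr^{1-\gamma/N}$. The density estimates in (D) and (R) have the following consequences for $y\in B_{r/2}(x)$:
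\begin{itemize}
\item if $\chi_F=\pm1$ on $B_t(y)$, then $\pm u(y)>0.9$;
\item if $\pm u>0.9$ on $B_t(y)$, then $\chi_F(y)=\pm1$.
\end{itemize}
Hence (R) applies in $B_{r/2}(x)$ with $\beta'\le C(\beta+r^{-\gamma/N})$. Moreover, $\partial F$ has a point within distance $t$ of $x$. Use the normal at that point as the new direction; it differs from the old one by at most $C\beta'$. For small $\vartheta$, the flatness of $u$ in $B_{4\vartheta r}(x)$ is then at most
\[
C\vartheta^{1/4}\beta+C\vartheta^{-1}r^{-\gamma/N}.
\]
Fix $\vartheta$ with $C\vartheta^{1/4}\le1/2$. By iteration, the flatness at radius $r_j=\vartheta^jR$ is at most $2^{-j}\beta+Cr_j^{-\gamma/N}$. Summing the changes of direction gives the first assertion.

Now let $N\le7$, let $u$ be entire, and let $x\in\Gamma$. By the Borel--Cantelli lemma, the events above hold almost surely for all large $h$. By Lemma \ref{l.approx} and (D), a sequence of blow-downs of $u$ converges to a nontrivial entire perimeter minimizer. This is a half-space by Simons' theorem \cite[Chapter 28]{Ma}. So $u$ is $o(1)$-flat along a sequence of radii tending to infinity. Hence it is $Cr^{-\alpha}$-flat in $B_r(x)$ for every large $r$. The corresponding directions satisfy $|\nu_{2r}-\nu_r|\le Cr^{-\alpha}$, and the last assertion follows.
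\end{proof}

Set $\alpha_0:=1/(200N)$, $\square:=(-T/2,T/2)^d$ and $\Omega:=\square\times\RR$.

\begin{lemma}\label{l.graph}
Fix $\beta,\ve_1\in(0,1/2)$. Let $T$ be large and $T^{\ve_1}\le h\le\sqrt T$. With probability at least $1-T^{-10}$, there are a $\beta$-Lipschitz function $\phi$ on $\RR^d$ with $|\phi|\le T^{1-\alpha_0}$, and a configuration $u$ on $\Omega$, such that
\begin{gather*}
u=\operatorname{sign}(x_N-\phi(x'))\quad\text{where }|x_N-\phi(x')|\ge h,\\
|\nabla u|\le C,\qquad\En(u;\Omega)\le\sigma T^d+CT^{d-\alpha_0}.
\end{gather*}
\end{lemma}
\begin{proof}
Let $Q$ be the standard unit cube, $H:=H_{e_N}$ and $T_1:=T+8T^{1-\alpha_0}$. Let $u$ be a cell minimizer in $T_1Q$, extended by $v_H$. Each event used below fails with probability smaller than any power of $1/T$.

By Theorem \ref{t.gen}, $\En(u;T_1Q)\le\sigma T_1^d+T^{d-1/4}$. Theorem \ref{t.gamma}(a), with $U=(T_1+\sqrt T)Q$ and $L=\lfloor T^{1/10}\rfloor$, gives a set $E$ with
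\[
P(E;U)\le T_1^d+CT^{d-1/40},\qquad\|u-\chi_E\|^2_{L^2(U)}\le CT^{d+1/5}.
\]
Let $\eta$ be a cutoff in $U$ which equals $1$ on $T_1Q$ and has $|\nabla\eta|\le C/\sqrt T$. Since $u=v_H$ where $\nabla\eta\ne0$, integration by parts gives $\int\eta\,\partial_N\one_E\ge T_1^d-CT^{d-3/10}$. Hence
\[
\int\eta\,(|\nabla\one_E|-\partial_N\one_E)\le CT^{d-1/40}.
\]
By Cauchy--Schwarz, $\int\eta|\partial_1\one_E|\le CT^{d-1/80}$. The Poincar\'e inequality in $x_1$, applied to $\eta(\one_E-\one_H)$, yields $\|u-\chi_H\|^2_{L^2(T_1Q)}\le CT^{N-1/80}$. By (D), we have $\pm u>0.9$ at all points of $T_1Q$ with $\pm x_N\ge T^{1-2\alpha_0}$ whose distance from the boundary is at least $T^{1-2\alpha_0}$.

Let $\Gamma':=\Gamma\cap(\square^h\times(-T/4,T/4))$. Around each $x\in\Gamma'$, $u$ is $CT^{-\alpha_0}$-flat at radius $T^{1-\alpha_0}$ in direction $e_N$. By Theorem \ref{t.reg}, it is $o(1)$-flat in direction $e_N$ at all radii down to $h/10$. Together with the height bound, this gives
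\[
|x_N-y_N|\le\beta|x'-y'|+h/10\qquad\text{for }x,y\in\Gamma'.
\]
Define $\phi(x'):=\inf_{y\in\Gamma'}(y_N+\beta|x'-y'|)$, truncated at $\pm T^{1-\alpha_0}$. Then $\Gamma'$ lies within vertical distance $h/10$ of the graph of $\phi$.

Away from $\Gamma$ we have $\Delta(1-|u|)\ge c(1-|u|)$. So $1-|u|$ and $|\nabla u|$ are at most $Ce^{-ch}$ where $x'\in\square$ and $h/2\le|x_N-\phi|\le h$. Interpolating to $\pm1$ in that region completes the proof.
\end{proof}

\section{The Proof of Theorem \ref{t.opt}}\label{s.opt}
Assume (H3) and $d\ge2$. The law of $a$ is invariant under all isometries, so we may take $Q_\nu=Q$ and $H_\nu=H$. For a function $\psi$ on $\RR^d$ write $A_\psi:=\{x_N>\psi(x')\}$.

Let $\psi$ be affine. Let $D$ be a box with vertical sides, whose top and bottom are at distance more than $1$ from the part of the graph of $\psi$ over its base. Translates of $D$ along the graph tile it, and the minimizers for $m$ fit together. Using them, with $v_{A_\psi}$ elsewhere, in an arbitrarily large cell problem gives
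\begin{equation}\label{e.tile}
\EE\,m(D,A_\psi)\ge\sigma P(A_\psi;D).
\end{equation}

\subsection{The Lower Bound}
Carry out this tiling with $D=TQ$. Each tile contributes at least $cT^{d-1}$ disjoint balls of radius $3$, centered where a lateral wall meets $\partial H$. On the wall, the glued configuration equals $v_H$. We claim that minimizing in any such ball $B$ lowers the energy by at least $c$, whatever the medium. This improves \eqref{e.tile} to $T^d\,\EE\sigma_T\ge\sigma T^d+cT^{d-1}$.

To prove the claim, extend $W$ by zero outside $[-1,1]$. It is then $C^{1,1}$, and truncation does not increase the energy. So the energy can be lowered by at least $c\|\Delta u-aW'(u)\|^2_{H^{-1}(B)}$. Suppose that this tends to zero along a sequence of media and configurations. By Caccioppoli's inequality, a subsequence converges weakly in $H^1_{\rm loc}(B)$ to a solution of $\Delta u=a_\infty W'(u)$, with $a_\infty$ bounded and $|u|\le1$. The limit equals $v_H$ on the wall, so it takes both values $1$ and $-1$ inside $B$. This contradicts the strong maximum principle.

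\subsection{The Cost of a Slope}
The next estimate must hold for non-affine data with no loss beyond a boundary term.

\begin{lemma}\label{l.slope}
Let $q\subset\RR^d$ be a cube of side $r\ge4$, and let $T\ge r$. Let $\psi$ be $C$-Lipschitz with $|\psi|\le T/2$, and put $p:=\fint_q\nabla\psi$. Then
\[
g:=\bar G(q\times(-T,T),A_\psi)\ge\sigma r^d(1+c|p|^2)-Cr^{d-1}.
\]
\end{lemma}
\begin{proof}
We may assume that $q=(0,r)^d$ and that $p_1$ is the largest component of $p$ in absolute value. Extend $\psi|_q$ by repeated even reflection in $x_2,\dots,x_d$, and make it independent of $x_1$ for $x_1\le0$ and for $x_1\ge r$. Let
\[
D_K:=(-2,r+2)\times(-K,K)^{d-1}\times(-2K,2K).
\]
Below, $o(1)$ refers to $K\to\infty$ with everything else fixed.

Let $A=A_{\psi(\cdot+y)+t}$, where $y\in\{0\}\times[0,2r]^{d-1}$ and $|t|\le K$. The part of $\partial A$ with $0<x_1<r$ is tiled by reflected and translated copies of $q\times(-T,T)$. Each copy has $\bar G=g$. Apply Lemma \ref{l.glue} in each copy contained in $D_K$ away from its collar, and use $v_A$ elsewhere. This gives
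\begin{equation}\label{e.strip}
\bar G(D_K,A)\le(2K)^{d-1}\big(gr^{1-d}+C+o(1)\big).
\end{equation}

Let $w$ be the average of $\one_A$ over $y$ and $t$. By Lemma \ref{l.convex}, $\hat G(D_K,w)$ obeys the same bound. The function $w$ is nondecreasing in $x_N$, and
\[
w=\frac12+\frac{x_N-\bar\psi(x_1)}{2K}\qquad\text{for }|x_N|\le K-T,
\]
where $\bar\psi$ is the average of $\psi$ over $x_2,\dots,x_d\in(0,r)$. All but a fraction $o(1)$ of the level sets of $w$ are thus of the form $A_{\bar\psi+t}$ with $|t|\le K$. One of these satisfies \eqref{e.strip}.

Since $\bar\psi(r)-\bar\psi(0)=rp_1$, the function $\bar\psi$ is within $C$ of $\bar\psi(0)+p_1x_1$ near both faces normal to $e_1$. By \eqref{e.G} and \eqref{e.tile},
\[
\bar G(D_K,A_{\bar\psi+t})\ge(2K)^{d-1}\Big(\sigma r\sqrt{1+p_1^2}-C-o(1)\Big).
\]
Letting $K\to\infty$ proves the lemma.
\end{proof}

\subsection{Straightening the Interface}
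Fix $\ve\in(0,1)$ and let $L$ be large, depending on $\ve$. We will bound $\EE\sigma_L$ using Lemma \ref{l.graph} with
\[
T:=L^{1/\alpha_0},\qquad h:=L^{\ve^2/100},
\]
and with $\beta$ a small dimensional constant. Let $M$ be a power of two in $[h^{5/\ve},2h^{5/\ve})$. A \emph{scale} is a number $k=2^{-j}L\ge1$ with $j\ge0$ an integer. Call $\phi$ \emph{admissible} if it is $\beta$-Lipschitz and $|\phi|\le T^{1-\alpha_0}$.

Fix scales $\bar k\le r$ and an offset $o\in[0,r)^d$. Let $\Sigma$ be the union of the boundaries of the cubes of the grid $o+r\ZZ^d$. For an admissible $\phi$, let $\phi_k(x')$ be its mean over $x'+[0,k]^d$. Let $\psi_k$ be the multilinear interpolation of the integers $\lfloor\phi_k\rfloor$ on $o+k\ZZ^d$. Put
\[
s_k:=\eta_k(\psi_{2k}-\psi_k),\qquad\eta_k:=\min\{1,(2-\operatorname{dist}(\cdot,\Sigma)/k)_+\}.
\]
We consider two cases, with sums running over scales.
\begin{itemize}
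\item[I.] $r\ge M$, \ $\bar k=r/M$, \ $s:=\sum_{k<\bar k}s_k$, \ $\psi:=\psi_{\bar k}$.
\item[II.] $r=\bar k=L$, \ $s:=-\psi_L+\sum_{k<L}s_k$, \ $\psi:=0$.
\end{itemize}

Let $b_k(x')$ be $1/k$ plus the sum of $|\phi_k(y)-\phi_k(y')|/k$ over neighboring points $y,y'$ of $o+k\ZZ^d$ in $B_{Ck}(x')$. Then $b_k\le C(\beta+1/k)$. On the grid, $\phi_{2k}$ is an average of $2^d$ nearby grid values of $\phi_k$. Hence, on $B_1(x')$,
\begin{equation}\label{e.b}
|\nabla\psi_k|+|\psi_{2k}-\psi_k|/k+|\nabla s_k|\le Cb_k(x').
\end{equation}
In particular $|\nabla s|\le C\log T$. The sums telescope on $\Sigma^1$, so $f=\phi+s$ satisfies
\begin{equation}\label{e.f}
|f-\psi|\le C_1\ \text{ on }\Sigma^1\cap\square,\qquad\text{and, in Case II, }\ |f|\le L/8\ \text{ on }\square.
\end{equation}
The second bound is where $\beta$ must be small. In both cases $|\phi\pm s|\le C_1T^{1-\alpha_0}$.

Let $\mathcal U$ be the class of configurations on $\Omega$ which equal $\operatorname{sign}(x_N-f(x'))$ where $|x_N-f(x')|\ge h$, for some measurable $f$ with $|f|\le C_1T^{1-\alpha_0}$. Let $\mathcal U_\psi$ be the subclass in which $f$ also satisfies \eqref{e.f}. Let $Y(\omega)$ and $Y_\psi(\omega)$ be the infima of $\En(\cdot;\Omega)$ over these classes in the medium $\omega$. Throughout, $\EE Y_\psi$ is computed with $\psi$ held fixed.

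Define the sheared medium and the sheared configuration by
\[
\omega^s:=\{(z',z_N+s(z')):z\in\omega\},\qquad u^s(x):=u(x',x_N-s(x')).
\]

\begin{lemma}\label{l.chain}
In either case and for each $o$, with probability at least $1-T^{-10}$, every admissible $\phi$ satisfies
\[
Y_\psi(\omega^s)\ge\EE Y_\psi-\frac{h^2T^d}{\sqrt{r\bar k}},\qquad Y(\omega^{-s})\ge\EE Y-\frac{h^2T^d}{\sqrt{r\bar k}}.
\]
\end{lemma}
\begin{proof}
We treat $Y_\psi$; the proof for $Y$ is the same. Divide $\RR^N$ into vertical columns over unit cubes of $\RR^d$. Members of $\mathcal U$ satisfy $\int W(u)\,dx_N\le2h$. So changing the medium in one column changes $Y_\psi$ by at most $Ch$.

Let $g,g'$ be deterministic functions which agree outside a set of $n$ columns. Conditionally on the other columns, $\omega^g$ and $\omega^{g'}$ have the same law, since a shear preserves the Poisson process in each column. McDiarmid's bounded differences inequality \cite{Mc}, applied conditionally to each of the two terms, gives
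\begin{equation}\label{e.mcd}
\PP\big(|Y_\psi(\omega^g)-Y_\psi(\omega^{g'})|>Ch\sqrt{nt}\,\big)\le4e^{-2t}.
\end{equation}
Likewise, $\PP\big(|Y_\psi-\EE Y_\psi|>Ch\sqrt{T^dt}\,\big)\le2e^{-2t}$.

For a scale $k\le\bar k$, consider the integers $\lfloor\phi_j(y)\rfloor$, where $j\in[k,\bar k]$ is a scale and $y\in(o+j\ZZ^d)\cap\Sigma^{Cj}\cap\square^{Cr}$. Since $d\ge2$, there are at most $CT^dr^{-1}k^{1-d}$ of them. As $\phi$ varies, this list takes at most $e^{t_k}$ values, where
\[
t_k:=CT^dr^{-1}k^{1-d}\log T\ge T .
\]
The list determines the class $\mathcal U_\psi$. It also determines the partial sum $s^{(k)}:=s-\sum_{j<k}s_j$ on $\square^1$, which is the only region that affects $Y_\psi$.

Pass from $0$ to $s$ through $s^{(\bar k)},s^{(\bar k/2)},\dots$. The step ending at $s^{(k)}$ involves at most $CT^dk/r$ relevant columns. Apply \eqref{e.mcd} with $t=t_k$, and take a union bound over the list. The change in that step is at most
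\[
Ch\sqrt{t_kT^dk/r}\le Ch\sqrt{\log T}\;\frac{T^d}{r}\,k^{1-d/2}\le Ch\sqrt{\log T}\;\frac{T^d}{r}.
\]
In the same way, for all $\psi$,
\[
|Y_\psi(\omega)-\EE Y_\psi|\le Ch\sqrt{T^dt_{\bar k}}\le Ch\sqrt{\log T}\;T^d/\sqrt{r\bar k}.
\]
There are at most $C\log T$ steps, and the total failure probability is at most $Ce^{-T}\log T$. The lemma follows.
\end{proof}

\subsection{The Upper Bound}
By Fubini's theorem and the Poisson tail bound, we can fix one realization $\omega$ with three properties:
\begin{itemize}
\item the conclusion of Lemma \ref{l.graph} holds;
\item every ball of radius $\log^2T$ centered in $B_{NT}$ contains at most $h$ points;
\item for each choice of $r$ in Case I, and in Case II, the conclusion of Lemma \ref{l.chain} holds for all but a fraction $T^{-5}$ of the offsets $o$.
\end{itemize}
We call these offsets \emph{good}. Let $u,\phi$ be given by Lemma \ref{l.graph}, and set
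\[
e(k):=\fint_\square|\nabla\phi_k|^2\le1,\qquad\mathcal R:=\frac1r+\sum_{k\le\bar k}\frac kr\,e(k).
\]

\textbf{Step A: the cost of the shear.} Write $\En^\omega$ for the energy on $\Omega$ in the medium $\omega$. We claim that
\begin{equation}\label{e.shear}
\En^{\omega^s}(u^s)+\En^{\omega^{-s}}(u^{-s})\le2\En^\omega(u)+Ch^3J,\qquad J:=\int_\square\sup_{B_1(x')}|\nabla s|^2\,dx'.
\end{equation}
Undo the shears, which have Jacobian one. The two gradient terms add up to $|\nabla u|^2+|\partial_Nu|^2|\nabla s|^2$. The coefficients of $W(u)$ are the values at $t=\pm1$ of
\[
t\mapsto\Psi\Big(\sum_{z\in\omega}\kappa\big(x-z+t(s(x')-s(z'))e_N\big)\Big).
\]
Where $W(u)\ne0$, at most $h$ points contribute, and they all have $|z'-x'|<1$. The second derivative in $t$ is thus at most $Ch^2\sup_{B_1(x')}|\nabla s|^2$. Finally, $\nabla u$ and $W(u)$ are bounded, and they vanish outside an interval of length $2h$ on each vertical line. This proves \eqref{e.shear}.

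We have $u^s\in\mathcal U_\psi$ and $u^{-s}\in\mathcal U$. For members of $\mathcal U$, the boundary term in $G(TQ,H)$ is at most $CT^{d-\alpha_0}$. Hence $\EE Y\ge\sigma T^d-CT^{d-\alpha_0}$, by \eqref{e.G} and \eqref{e.tile}. Recall that $T^{-\alpha_0}=1/L\le1/r$. Combining \eqref{e.shear} with Lemmas \ref{l.graph} and \ref{l.chain}, we obtain, for good offsets,
\begin{equation}\label{e.key}
T^{-d}\,\EE Y_\psi\le\sigma+\frac{Ch^2}{\sqrt{r\bar k}}+Ch^3T^{-d}J .
\end{equation}

\textbf{Step B: averaging over the offset.} Let $\langle\cdot\rangle$ denote the average over $o$. Each difference in $b_k$ is an integral of $\nabla\phi_k$ along a grid edge. If $x'-o$ is held fixed modulo $r\ZZ^d$, these edges are uniformly distributed as $o$ varies. So the mean of $b_k^2$, over $o$ and over any one of $\square$, $\square\cap\Sigma^{Ck}$ and $\square\cap\Sigma$, is at most $C(e(k)+k^{-2})$. Here boundary effects contribute $O(r/T)$, and $r/T\le k^{-2}$.

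The set $\Sigma^{Ck}$ has volume fraction at most $Ck/r$. By \eqref{e.b} and Cauchy--Schwarz over the scales,
\begin{equation}\label{e.J}
T^{-d}\langle J\rangle\le C\mathcal R\log T .
\end{equation}

In Case I, let $q$ range over the cubes of the grid $o+r\ZZ^d$ contained in $\square$, and put $p_q:=\fint_q\nabla\psi$. The mean of $\nabla\phi$ over $q$ is the value of $\nabla\phi_r$ at the lowest corner of $q$. It differs from $p_q$ by at most
\[
\frac Cr\fint_{\partial q}|\phi-\psi|\le\frac Cr\fint_{\partial q}\Big(1+\sum_{k<\bar k}k\,b_k\Big).
\]
Squaring and averaging, we get
\begin{equation}\label{e.e}
e(r)\le C\big\langle\operatorname{mean}_q|p_q|^2\big\rangle+C\mathcal R\log T .
\end{equation}

\textbf{Step C: decay of the slopes.} Consider Case I. For members of $\mathcal U_\psi$, the boundary term in $G(q\times(-T,T),A_\psi)$ is at most $Chr^{d-1}$. Lemma \ref{l.slope} gives
\[
T^{-d}\,\EE Y_\psi\ge\sigma+c\operatorname{mean}_q|p_q|^2-Ch/r .
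\]
Insert this in \eqref{e.key} and average over $o$. The other offsets contribute $O(T^{-5})$, because $p_q$ is bounded. By \eqref{e.J} and \eqref{e.e},
\[
e(r)\le h^4\Big(\frac{\sqrt M}{r}+\sum_{k\le r/M}\frac kr\,e(k)\Big)\qquad\text{for all scales }r\ge M .
\]
Let $Z:=\max_kk^{1-\ve}e(k)$. Scales below $M$ contribute at most $M$ to this maximum, so
\[
Z\le M+h^4\sqrt M+C_\ve h^4M^{-\ve}Z .
\]
Since $M^\ve\ge h^5$, the last term can be absorbed. Therefore
\begin{equation}\label{e.decay}
e(k)\le4h^4M\,k^{-1+\ve}\qquad\text{for all scales }k .
\end{equation}

\textbf{Step D: conclusion.} Consider Case II. Members of $\mathcal U_0$ equal $\pm1$ for $\pm x_N\ge L/4$. For each grid cube $q\subset\square$, their boundary term in $G(q\times(-L/2,L/2),H)$ is at most $ChL^{d-1}$. By \eqref{e.G} and stationarity,
\[
T^{-d}\,\EE Y_0\ge\EE\sigma_L-Ch/L .
\]
Choose a good offset with $J\le2\langle J\rangle$. Then \eqref{e.key}, \eqref{e.J} and \eqref{e.decay} give
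\[
\EE\sigma_L-\sigma\le h^4\Big(\frac1L+\sum_{k\le L}\frac kL\,e(k)\Big)\le C_\ve h^8M\,L^{-1+\ve}\le C_\ve L^{-1+2\ve}.
\]
As $\ve$ is arbitrary, Theorem \ref{t.opt} is proved. \qed

\appendix
\section{Changing the Boundary Data}
\begin{lemma}\label{l.glue}
There is $\Lambda=\Lambda(\Theta)$ with the following property. For every box $D$, configuration $u$ and set $A$, there is a configuration $\tilde u$ which equals $v_A$ on $\partial D$ and satisfies
\[
\En(\tilde u;D)\le\En(u;D)+\Lambda\int_S|u-\chi_A|^2+CP(A;S^1).
\]
\end{lemma}
\begin{proof}
Let $\eta:=\sin\big(\frac\pi2\min\{1,\operatorname{dist}(\cdot,\partial D)\}\big)$, so that $|\nabla\eta|^2\le\frac{\pi^2}4(1-\eta^2)$. Set $\tilde u:=\eta u+(1-\eta)v_A$, which equals $u$ in $D\setminus S$. In $S$ we have
\[
\nabla\tilde u=\eta\nabla u+X,\qquad X:=(u-v_A)\nabla\eta+(1-\eta)\nabla v_A .
\]
By Cauchy--Schwarz,
\[
|\nabla\tilde u|^2\le|\nabla u|^2+\frac{|X|^2}{1-\eta^2}\le|\nabla u|^2+5|u-v_A|^2+2|\nabla v_A|^2 .
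\]
Also $W(\tilde u)\le4|u-\chi_A|^2+4|v_A-\chi_A|^2$. Integrate over $S$ and use \eqref{e.profile}.
\end{proof}

\end{document}
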